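\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\CH}{\mathrm{CH}}\newcommand{\Griff}{\mathrm{Griff}}
\newcommand{\Jac}{\mathrm{Jac}}\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\End}{\mathrm{End}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cA}{\mathcal A}\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title[Ceresa and Gross--Kudla--Schoen cycles of superelliptic curves]{Uniform non-triviality of algebraic cycles associated to superelliptic curves via a height inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
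The \textit{Ceresa cycle} and the \textit{Gross--Kudla--Schoen modified diagonal cycle} of a very general curve of genus at least $3$ have infinite order modulo algebraic equivalence. We prove this for \emph{every} member of certain families of curves of bounded gonality. For each $n\ge3$ there is a bound $m_0(n)$ such that both cycles of the curve $y^m=f(x)$ have infinite order in the Griffiths group, for all $m\ge m_0(n)$ and all complex polynomials $f$ of degree $n$ that are not perfect powers. If $m$ is a prime power, the translates of the modified diagonal span a subgroup of rank $\gg_n m^2$. The main ingredient is a lower bound for the Beilinson--Bloch heights of the components of the modified diagonal. It is uniform in $f$ and in the decomposition of the Jacobian.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Ceresa and Gross--Kudla--Schoen cycles}
Let $X$ be a smooth projective complex curve with a base point $o$. The \textit{Ceresa cycle} $X_o^+-X_o^-$ on $\Jac(X)$ and the \textit{Gross--Kudla--Schoen cycle} $\Delta_{GKS}(X,o)$ on $X^3$ are homologically trivial $1$-cycles. Their classes modulo algebraic equivalence lie in Griffiths groups and are independent of $o$. Throughout, Chow and Griffiths groups have rational coefficients, so ``nontrivial'' means ``of infinite order''.

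Both classes vanish if $X$ is hyperelliptic. They are nontrivial for a very general curve of genus at least $3$ by Ceresa's theorem \cite{Ce}. It is much harder to control all the members of a family. The cycle may become torsion at special parameters, and it may become algebraically trivial at parameters where the Hodge structure of the Jacobian decomposes. Our main theorem gives families in which there is no exceptional parameter at all.

For $f\in\CC[x]$ which is not a perfect power, let $X_{f,m}$ be the smooth projective model of $y^m=f(x)$.

\begin{thm}\label{thm:main}
For every $n\ge3$ there is a constant $m_0(n)$ with the following property. Let $m\ge m_0(n)$, and let $f\in\CC[x]$ be any polynomial of degree $n$ which is not a perfect power. Then the Ceresa cycle and the Gross--Kudla--Schoen cycle of $X_{f,m}$ have infinite order modulo algebraic equivalence.
\end{thm}

The main point is that $m_0$ does not depend on $f$. For instance, once $m\ge m_0(3)$, the trigonal curve
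\[
y^m=x(x-1)(x-\lambda)
\]
has algebraically nontrivial Ceresa cycle for \emph{every} $\lambda\in\CC\smallsetminus\{0,1\}$. In general we obtain $(n-2)$-parameter families of curves of gonality at most $n$. The hypothesis $n\ge3$ is necessary, since $X_{f,m}$ is hyperelliptic for $n=2$. Some lower bound on $m$ is also necessary, since all Picard curves $(m,n)=(3,4)$ have algebraically trivial Ceresa cycle \cite{LS}. The conclusion passes to every curve dominating $X_{f,m}$. Taking $f=x^2(1-x)$, it therefore holds for all Fermat curves of degree at least $m_0(3)$.

Theorem \ref{thm:main} follows from a more precise statement. Let $\sigma$ be the automorphism $(x,y)\mapsto(x,\zeta y)$, where $\zeta=e^{2\pi i/m}$.

\begin{thm}\label{thm:rank}
For every $n\ge3$ there are constants $c(n)>0$ and $m_1(n)$ with the following property. Let $m\ge m_1(n)$ be a prime power, let $f$ be as in Theorem \ref{thm:main}, and put $X=X_{f,m}$. Then the translates of $\Delta_{GKS}(X,o)$ under $\langle\sigma\rangle^3$ span a subspace of $\Griff^2(X^3)$ of dimension at least $c(n)m^2$.
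\end{thm}

\subsection{Components of the modified diagonal and a height inequality}
By specialization it is enough to treat $f\in\overline\QQ[x]$. Let $m$ be a prime power, let $o$ be a fixed point of $\sigma$, and write $\Delta=\Delta_{GKS}(X,o)$. Let $V_k\subset H^1(X,\CC)$ be the $\zeta^k$-eigenspace of $\sigma^*$, and let $e_k\in\End(\Jac X)\otimes\CC$ be the projector onto it. By a \textit{piece} of $V_j$ we mean a nonzero subspace $B\subset V_j$ whose orthogonal projector $e_B$ lies in $\End(\Jac X)\otimes\CC$. We call $(k,j,l)\in(\ZZ/m)^3$ a \textit{regular triple} if
\[
k+j+l=0,\qquad \gcd(k,m)=\gcd(l,m)=1,\qquad\gcd(j,m)\le2 .
\]
For such a triple and a piece $B$ of $V_j$, put
\[
h(k,B)=\frac1{[K:\QQ]}\big\langle\Delta,\ (e_k\otimes e_B\otimes e_l)\Delta\big\rangle ,
\]
where $\langle\ ,\ \rangle$ is the Beilinson--Bloch pairing over a sufficiently large number field $K$.

\begin{thm}\label{thm:height}
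Let $n\ge3$ and $\epsilon>0$. There is a constant $C(n,\epsilon)$ with the following property. Let $m>C(n,\epsilon)$ be a prime power, and let $f\in\overline\QQ[x]$ have degree $n$ and not be a perfect power. Let $\cT$ be a set of at least $\epsilon m^2$ regular triples, and choose a piece $B\subset V_j$ for each of them. Then
\[
\frac1{|\cT|}\sum_{(k,j,l)\in\cT}\frac{h(k,B)}{\dim B}\ \ge\ \frac1m\Big(\frac{\log m}{24}-C(n,\epsilon)\Big).
\]
\end{thm}

Since $B$ is arbitrary, we can choose it so that $V_k\otimes B\otimes V_l$ cannot support an algebraically trivial cycle, without knowing how $\Jac(X)$ decomposes. This is how Theorem \ref{thm:height} implies Theorem \ref{thm:rank}.

To prove Theorem \ref{thm:height}, we bound $h(k,B)$ from below by a sum, over the archimedean places, of differences of Dirichlet energies. The main terms come from the places where one of the three characters has nearly trivial local monodromy. The positive and the negative energies both contribute a multiple of $\log m$, and the positive ones win when $n\ge3$. If two roots of $f$ are at relative distance $e^{-\Lambda}$ at some place, then the error at that place is $O(\log\Lambda)$ on average over $\cT$, whereas the positive energies gain a multiple of $\Lambda$. This gives the uniformity in $f$.

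\subsection{History and future directions}
Harris \cite{Ha} and Bloch \cite{Bl} gave the first explicit curve with algebraically nontrivial Ceresa cycle, the Fermat quartic. Otsubo \cite{Ot} extended Harris's numerical non-vanishing result to Fermat curves of degree at most $1000$. Modulo rational equivalence, Chow--Heegner points were used by Eskandari--Murty \cite{EM} for Fermat curves, and by Kerr--Li--Qiu--Yang \cite{KLQY} and Lupoian--Rawson \cite{LR} for modular curves. As the last section of \cite{KLQY} explains, such points cannot detect the Griffiths class. That limitation is the starting point of this paper. In the other direction, non-hyperelliptic curves with algebraically trivial Ceresa cycle were found by Beauville--Schoen \cite{BS} and Laga--Shnidman \cite{LS}.

For families, the closest results are those of Gao--Zhang \cite{GZ} and Shnidman--Sweeting \cite{SS}. The former prove a Northcott property for the height of $\Delta$ on a dense open subset of the moduli space. The latter prove non-triviality in the Griffiths group for a positive proportion of plane curves of each degree at least $4$ over a number field, and for $100\%$ of the members of a pencil of quartics. Both allow exceptional members. Apart from families that dominate one fixed curve, we know of no earlier positive-dimensional family in which every member was shown to have algebraically nontrivial Ceresa cycle.

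Our basic tool is S.-W.~Zhang's height formula \cite{Z2}. The energies that occur are components of the Zhang--Kawazumi invariant \cite{Z2,Ka}. Wilms has used the arithmetic Hodge index theorem together with this invariant \cite{W1}, and has bounded it from below with matrix-valued test functions \cite{W2}. Our use of nontrivial monodromy in Lemma \ref{lem:functions} is the idea behind the Hardy inequality of Laptev--Weidl \cite{LW}.

We do not settle whether all non-hyperelliptic curves of large genus have algebraically nontrivial Ceresa cycle. In particular, we say nothing about $y^3=f(x)$ with $\deg f$ large. Section \ref{sec:remarks} discusses the limits of the method.

\section{The Ceresa cycle and the Gross--Kudla--Schoen cycle}

\subsection{The two cycles}\label{sec:cycles}
Let $X_o^+$ be the image of $X$ in $J=\Jac(X)$ under $P\mapsto P-o$, and let $X_o^-=[-1]_*X_o^+$. For $\emptyset\ne I\subset\{1,2,3\}$, let $X_I\subset X^3$ be the curve on which the coordinates in $I$ agree and the others equal $o$. Following \cite{GK,GS}, put
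\[
\Delta_{GKS}(X,o)=\sum_I(-1)^{|I|+1}X_I .
\]
We use two facts modulo algebraic equivalence. First, $\Delta_{GKS}$ is the image of the Ceresa cycle under a correspondence \cite[Theorem 1.5.5]{Z2}. So it suffices to prove that $\Delta_{GKS}$ is nontrivial. Second, a map $X'\to X$ of degree $d$ pushes $\Delta_{GKS}(X')$ forward to $d\,\Delta_{GKS}(X)$. So non-triviality passes from $X$ to $X'$.

\subsection{The curves $X_{f,m}$}\label{sec:curves}
Until Section \ref{sec:proof}, $m$ is a prime power which is large in terms of $n$ (in particular $m>2n$), and
\[
f=\prod_{i=1}^{N-1}(x-x_i)^{a_i}\in\overline\QQ[x],\qquad \sum_{i<N}a_i=n,\qquad\gcd(a_1,\dots,a_{N-1})=1,
\]
with distinct $x_i$. Put $x_N=\infty$, $a_N=-n$ and $r=N-2$. Thus $3\le N\le n+1$. Some $a_i$ is prime to $m$, so $\sigma$ has a fixed point $o$ on $X=X_{f,m}$. We have $V_0=0$. If $\gcd(k,m)\le2$, then $bk\ne0$ in $\ZZ/m$ for $1\le b\le n$, and the Chevalley--Weil formula gives
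\begin{equation}\label{eq:CW}
\dim V_k=r,\qquad \dim V_k^{0,1}=\sum_{i=1}^N\Big\{\frac{a_ik}m\Big\}-1 ,
\end{equation}
where braces denote the fractional part. In particular $V_k$ has pure type $(1,0)$ if moreover $0<k<m/n$.

Identify $\End(J)\otimes\QQ$ with the algebra of classes in $\Pic(X^2)\otimes\QQ$ which are trivial on $o\times X$ and $X\times o$. Its complexification $\cA$ is the commutant of the Hodge group in $\End H^1(X,\CC)$. Let $t\mapsto t^\dagger$ be the $\CC$-linear Rosati involution. We fix a number field $K$ containing $\zeta$, over which the $x_i$ and $\End(J)$ are defined and $X$ has split semistable reduction. For every embedding $v\colon K\to\CC$, the algebra $\cA$ acts on the harmonic $1$-forms of $X_v$, and $\bar t^{\,\dagger}$ is the adjoint of $t$ for the inner product $\int\omega\wedge*\bar\eta$. Hence $e_k$ and $e_B$ act as orthogonal projectors at every $v$, with ranks independent of $v$.

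\subsection{The height pairing}\label{sec:facts}
For $t\in\End(J)$, let $[t]$ be the corresponding line bundle on $X^2$, with the adelic metric pulled back from the canonical metric of the rigidified Poincar\'e bundle. Let $\theta_t$ be the restriction of $-[t]$ to the diagonal $D$. We extend these definitions and all pairings $\CC$-linearly. Then $\theta_t=\theta_{t^\dagger}$.

Let $e\in\cA$ be an orthogonal projector. Then $\theta_e$ is a nef adelic $\mathbb R$-line bundle whose degree is the rank of $e$. If $(\omega_a)$ is an orthonormal basis of the image of $e$ at an embedding $v$, then (with the two factors suitably ordered)
\begin{equation}\label{eq:curv}
c_1[e]=-\sum_ap_1^*\omega_a\wedge p_2^*(*\bar\omega_a),\qquad c_1(\theta_e)=\sum_a\omega_a\wedge*\bar\omega_a .
\end{equation}
We use the following known facts. Sums over $v$ run over the finite places and the complex embeddings of $K$, and the weights $\log N(v)$ are absorbed in the Green functions.

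\begin{enumerate}
\item[(F1)] $\langle\Delta,(t_1\otimes t_2\otimes t_3)\Delta\rangle=[t_1]\cdot[t_2]\cdot[t_3]$ for $t_i\in\cA$ \cite[Theorem 2.3.5]{Z2}.
\item[(F2)] The pairing is compatible with correspondences (see \cite[\S2.1]{Z2} and \cite{Ku}). In particular $\langle\Delta,\Gamma_*y\rangle=\langle\Gamma^*\Delta,y\rangle$ for a curve $C$, a cycle $\Gamma\in\CH^2(C\times X^3)$ and $y\in\Pic^0(C)$.
\item[(F3)] $[1]=\mathcal O(D)_a-p_1^*\xi-p_2^*\xi$, where $\xi$ is an adelic line bundle of degree $1$ and $\mathcal O(D)_a$ carries the admissible metric. Put $g_v=-\log\|1\|_v$. At an embedding, $g_v$ is the Arakelov Green function. At a finite place, its value at the point given by a product of two components of the semistable fibre is the value of the Green function of the reduction graph at the two vertices. In both cases $g_v$ is a positive semidefinite kernel on measures of total mass zero. See \cite{Z1,Z2,Yu}.
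\item[(F4)] The Deligne pairings of $[t]$ and $[t']$ along the two projections are $-\theta_{t^\dagger t'}$ and $-\theta_{tt'^\dagger}$, in some order. The Deligne pairing of $[1]$ and $p_2^*L$ along $p_1$ is the flat bundle of class $L-(\deg L)o$, rigidified at $o$. This is the description of the metrized Poincar\'e bundle as a Deligne pairing; see \cite{Fa,Z2,Yu}.
\item[(F5)] (Hodge index theorem \cite{Fa,Z1}.) An integrable adelic $\mathbb R$-line bundle $L$ of degree $0$ on $X$ satisfies $-L^2\ge\sum_{v\mid\infty}\iint g_v\,c_1(L)\otimes c_1(L)$. The difference is a N\'eron--Tate height plus the energies at the finite places.
\end{enumerate}

The cycle $\Delta$ is fixed by $\sigma\times\sigma\times\sigma$. Therefore
\begin{equation}\label{eq:inv}
(e_k\otimes e_B\otimes1)\Delta=(e_k\otimes e_B\otimes e_l)\Delta,\qquad(e_k\otimes e_{-k}\otimes1)\Delta=0 .
\end{equation}

\subsection{A criterion for algebraic non-triviality}
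The following lemma is a version for heights of Griffiths's observation that algebraically trivial cycles see only Hodge structures of level one.

\begin{lem}\label{lem:criterion}
Let $(k,j,l)$ be a regular triple such that $V_k$ and $V_l$ have pure type $(1,0)$ and $V_j^{1,0}\ne0$. If $h(k,B)\neq0$ for every piece $B$ of $V_j$, then $(e_k\otimes e_j\otimes e_l)\Delta$ is nonzero in $\Griff^2(X^3)\otimes\CC$.
\end{lem}

\begin{proof}
Let $G$ be the group of complex points of the Hodge group of $X$. Choose an irreducible $G$-submodule $B\subset V_j$ with $B^{1,0}\ne0$. It is a piece, because $\cA$ is the commutant of $G$ and is closed under adjoints. Let $U\subset V_k\otimes B\otimes V_l$ be a nonzero $G$-submodule. The contraction $U\otimes(V_k\otimes V_l)^\vee\to B$ is nonzero, hence surjective, and it respects Hodge types. So $U^{3,0}\ne0$.

Put $t=e_k\otimes e_B\otimes e_l$, and let $C$, $\Gamma$, $y$ be as in (F2). The image of $H^1(C,\QQ)$ in $H^3(X^3,\QQ)$ is a sub-Hodge structure with no $(3,0)$-part. By the first paragraph, $t$ kills it. For $\Gamma'\in\CH^2(C\times X^3)$, the point $\Gamma'^*\Delta\in\Pic^0(C)\otimes\QQ$ depends only on the map $\Gamma'_*\colon H^1(C)\to H^3(X^3)$, and does so linearly, by functoriality of the Abel--Jacobi map. Extending scalars to $\CC$ gives $(t\circ\Gamma)^*\Delta=0$. Hence $\langle\Delta,t\,\Gamma_*y\rangle=0$ by (F2).

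If $z=(e_k\otimes e_j\otimes e_l)\Delta$ were algebraically trivial, it would be a $\CC$-linear combination of cycles $\Gamma_*y$ defined over $\overline\QQ$. Since $tz=t\Delta$, we would get $h(k,B)=0$.
\end{proof}

\section{A height inequality for superelliptic curves}

In this section we prove Theorem \ref{thm:height}. Let $(k,j,l)$ be a regular triple and let $B\subset V_j$ be a piece of dimension $q$. Write $\theta_k=\theta_{e_k}$ and $\theta_B=\theta_{e_B}$. The letter $C$ now denotes positive constants depending only on $n$, unless other arguments are indicated.

\subsection{Reduction to the archimedean places}
Put $\mu=c_1(\theta_k)$, $\mu_B=c_1(\theta_B)$ and $\nu=-c_1[e_k]\,c_1[e_{-k}]$.

\begin{lem}\label{lem:finite}
At every finite place $v$ we have $c_1[e_k]\,c_1[e_B]=0$ and $\int g_v\,(\nu-\frac1r\mu\otimes\mu)\ge0$.
\end{lem}

\begin{proof}
For $d=\gcd(k,m)$ or $\gcd(j,m)$, let $J_d$ be the isogeny factor of $J$ on which $\QQ[\sigma]$ acts through $\QQ(\zeta^d)$. It has good reduction, by a classical argument (cf.\ \cite{Mo}). Indeed, otherwise the rational character group of the torus in its Raynaud extension would be a nonzero $\QQ(\zeta^d)$-vector space. Then every embedding of $\QQ(\zeta^d)$ would occur in $\operatorname{Lie}J_d$. This is impossible, because $V_d$ has pure type $(1,0)$.

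Let $\mathcal X$ be the minimal regular model of $X$ at $v$. The maps $X\to J_d$ extend to $\mathcal X$. Hence $[e_{\pm k}]$ and $[e_B]$ are combinations of line bundles on $\mathcal X\times\mathcal X$, pulled back from Poincar\'e bundles of abelian schemes. So our measures are finite sums of point masses, indexed by pairs of components $X_a,X_b$ of the special fibre, and the masses are intersection numbers on $X_a\times X_b$. The class of $[t]$ on $X_a\times X_b$ is the $(a,b)$-block of the endomorphism that $t$ induces on the product of the Jacobians of the normalized components.

A component with trivial stabilizer in $\langle\sigma\rangle$ is birational to a component of the model $\mathcal X/\langle\sigma\rangle$ of $\PP^1$. So it is rational and carries no mass. On the other hand, $\sigma\times1$ multiplies $c_1[e_k]\,c_1[e_B]$ by $\zeta^{\pm l}$, which is a primitive $m$th root of unity. Thus the components with nontrivial stabilizer carry no mass of this measure either. This proves the first claim.

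The measure $\nu$ is invariant under $\sigma\times1$ and $1\times\sigma$. It vanishes at $(a,b)$ if $a$ and $b$ lie in different orbits, because $e_k\in\CC[\sigma]$. Its marginals equal $\mu\geq0$, by (F4). If $\rho_O$ is the uniform probability measure on an orbit $O$, it follows that
\[
\nu-\tfrac1r\mu\otimes\mu=\sum_O\mu(O)\,\big(\rho_O-\tfrac1r\mu\big)\otimes\big(\rho_O-\tfrac1r\mu\big).
\]
The second claim now follows from (F3).
\end{proof}

Fix an embedding $v$, and use it to regard $f$ as a complex polynomial. Let $P$ be the complement in $\CC$ of the roots of $f$. For $s\in\frac1m\ZZ/\ZZ$, call a multivalued function or form on $P$ \textit{$s$-twisted} if it has the same monodromy as $f^s$. These are the eigenfunctions and eigenforms of $\sigma$ on $X_v$. Call $s$ \textit{generic} if $bs\ne0$ for $1\le b\le n$. For generic $s$, let $\cH_s$ be the $r$-dimensional space of square-integrable $s$-twisted harmonic $1$-forms, with the norm of $L^2(P)$. Put
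\[
\mathcal D(u)=\frac1{2\pi}\int_P|du|^2,\qquad E(\alpha)=\sup_u\frac{|\int_Pu\alpha|^2}{\mathcal D(u)} .
\]
Here $\alpha$ is a twisted $2$-form, of integral zero if the twist is trivial, and $u$ runs over the nonconstant functions of finite energy with the opposite twist.

There is a unit $w_v\in(\ZZ/m)^\times$, determined by $v(\zeta)$, such that at $v$ the spaces $V_k$ and $V_j$ become $\cH_s$ and $\cH_{s'}$, where
\begin{equation}\label{eq:s}
s=w_vk/m,\qquad s'=w_vj/m,\qquad s''=s+s'=-w_vl/m .
\end{equation}
All three are generic, and $w_v$ takes each value equally often as $v$ varies. Choose orthonormal bases $(\omega_a)$ of $\cH_s$ and $(\eta_b)$ of the image of $e_B$ in $\cH_{s'}$. Push $\mu$ and $\mu_B$ forward to $P$, so that $\mu=\sum|\omega_a|^2$ and $\mu_B=\sum|\eta_b|^2$. Put $\beta_{aa'}=\omega_a\wedge*\bar\omega_{a'}-\delta_{aa'}\mu/r$, and define
\[
I_v^+=\frac1{2(r+1)}\sum_{a,a'}E(\beta_{aa'})+\frac r2\,E\Big(\frac\mu r-\frac{\mu_B}q\Big),\qquad
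I_v^-=\frac1q\sum_{a,b}E(\omega_a\wedge\eta_b).
\]

\begin{prop}\label{prop:global}
The number $h(k,B)$ is real, and
\[
\frac{m\,h(k,B)}q\ \ge\ \frac1{[K:\QQ]}\sum_{v\colon K\to\CC}\big(I_v^+-I_v^-\big).
\]
\end{prop}

\begin{proof}
By (F3), (F4) and the induction formula for arithmetic intersection numbers \cite{CT},
\begin{equation}\label{eq:induction}
[1]\cdot[t]\cdot[t']=\theta_t\cdot\theta_{t'}+\xi\cdot(\theta_{t^\dagger t'}+\theta_{tt'^\dagger})+\sum_v\int g_v\,c_1[t]\,c_1[t'] .
\end{equation}
A $1$-form of norm one on $P$ has norm $\sqrt m$ on $X_v$, and Dirichlet integrals on $X_v$ are $m$ times those on $P$. Hence the Green energy on $X_v$ of $\alpha/m$ is $E(\alpha)/m$.

Take $(t,t')=(e_k,e_B)$. Then $t^\dagger t'=tt'^\dagger=0$, because $j\ne-k$. By \eqref{eq:curv}, at an embedding the form $-c_1[e_k]\,c_1[e_B]$ is the sum of the forms $\alpha\otimes\bar\alpha$ with $\alpha=\omega_a\wedge\eta_b/m$. Using (F1), \eqref{eq:inv} and Lemma \ref{lem:finite}, we get
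\begin{equation}\label{eq:h}
[K:\QQ]\,h(k,B)=\theta_k\cdot\theta_B-\frac qm\sum_{v\mid\infty}I_v^- .
\end{equation}

Next take $(t,t')=(e_k,e_{-k})$. The left side of \eqref{eq:induction} vanishes by (F1) and \eqref{eq:inv}, so
\[
0=\theta_k^2+2\,\xi\cdot\theta_k-\sum_v\int g_v\,\nu .
\]
The class of $\theta_k-ro$ is $\sigma$-invariant of degree zero, hence trivial. So $[1]\cdot p_1^*\theta_k\cdot p_2^*\theta_k=0$ by (F4). By (F3) and the induction formula, this reads
\[
0=\theta_k^2-2r\,\xi\cdot\theta_k+\sum_v\int g_v\,\mu\otimes\mu .
\]
At an embedding, take the $\omega_a$ of pure Hodge type. Then \eqref{eq:curv} shows that $\nu-\frac1r\mu\otimes\mu$ is the sum of the forms $\alpha\otimes\bar\alpha$ with $\alpha=\beta_{aa'}/m$. Eliminating $\xi\cdot\theta_k$ and applying Lemma \ref{lem:finite}, we obtain
\begin{equation}\label{eq:theta2}
\Big(1+\frac1r\Big)\theta_k^2\ \ge\ \frac1m\sum_{v\mid\infty}\sum_{a,a'}E(\beta_{aa'}).
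\end{equation}

Finally, apply (F5) to $L=\theta_k/r-\theta_B/q$. Since $\theta_B^2\ge0$, we have
\[
\frac{\theta_k\cdot\theta_B}q\ \ge\ \frac{\theta_k^2}{2r}-\frac r2L^2\ \ge\ \frac1m\sum_{v\mid\infty}I_v^+ ,
\]
where the last step uses \eqref{eq:theta2}. Together with \eqref{eq:h}, this proves the proposition.
\end{proof}

\subsection{Twisted functions and harmonic forms}
We keep the embedding $v$ fixed. After an affine change of coordinate and a renumbering, the set of roots has diameter $1$, and $x_1$ belongs to a pair of roots at the minimal distance $\delta$. Put $\Lambda=1+\log(1/\delta)$. The \textit{ends} are the disjoint discs
\[
U_i=\{|x-x_i|\le\delta/3\}\quad(i<N),\qquad U_N=\{|x-x_1|\ge3\}.
\]
Let $z_i$ be the obvious coordinate identifying $U_i$ with the unit disc. Write $\|s\|$ for the distance from $s$ to $\ZZ$. For generic $s$, put
\[
\varepsilon_i(s)=\|a_is\|,\qquad R(s)=\Big(\sum_{i=1}^N\varepsilon_i(s)\Big)^{-1},\qquad Y(s)=\sum_{b=1}^n\frac1{\|bs\|},
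\]
\[
\varrho(s,\Lambda)=\min\big(Y(s),\sqrt{Y(s)\Lambda}\,\big).
\]
Note that $R(s)\le1/\varepsilon_i(s)\le Y(s)$. Considering the cases $\Lambda\le Y(s)$ and $\Lambda>Y(s)$ separately, we see that
\begin{equation}\label{eq:rho}
\min\big(Y(s),\ \sqrt{R(s)\Lambda}+\Lambda\big)\le2\varrho(s,\Lambda).
\end{equation}

For a twisted function $u$, let $\gamma_i(u)$ be its quadratic mean on $\partial U_i$. Let $c(u)$ be the mean of $|u|$ on $\Omega=\{2\le|x-x_1|\le4\}$.

\begin{lem}\label{lem:functions}
Let $s,s'$ be generic, let $u$ be $s$-twisted with $\mathcal D(u)=1$, and let $\eta\in\cH_{s'}$ have norm $1$. Then
\begin{enumerate}
\item[(a)] $c(u)$ and all $\gamma_i(u)$ are at most $\sqrt{R(s)}+C\sqrt\Lambda$;
\item[(b)] $\|u\eta\|\le c(u)+C\sqrt{\Lambda+Y(s')}$;
\item[(c)] $\|u\eta\|^2\le C\,Y(s)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $i<N$, let $u_i(t)$ be the quadratic mean of $u$ on the circle $|x-x_i|=e^t$. This circle encloses $b(t)\in[1,n]$ roots, counted with multiplicity. Fourier expansion on the circle gives
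\begin{equation}\label{eq:hardy}
\mathcal D(u)\ge\int\big(u_i'(t)^2+\|b(t)s\|^2u_i(t)^2\big)\,dt ,
\end{equation}
and likewise for the energy in any range of $t$. It follows that $u_i(t)^2\le Y(s)$ for all $t$. It also follows that the energy in the end $U_i$ is at least $\varepsilon_i(s)\gamma_i(u)^2$, for every $i\le N$. Summing over the ends, we get $\min_i\gamma_i(u)^2\le R(s)$.

The single-valued function $w=|u|-c(u)$ has $\mathcal D(w)\le1$. Define $w_i(t)$ as above. The Poincar\'e and trace inequalities on $\Omega$ give $w_i(\log3)\le C$. Since $\int w_i'^2\le1$, we get $w_i(t)^2\le C(1+|t|)$. In particular $|\gamma_i(u)-c(u)|\le C\sqrt\Lambda$ for all $i\le N$. This proves (a).

Let $d(x)$ be the distance from $x$ to the nearest root $x_i$. The density of $|\eta|^2$ is subharmonic on $P$. Apply the mean value inequality on the disc of radius $d(x)/2$ about $x$, and then Fubini's theorem. For any $\phi\ge0$ this gives
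\[
\int\phi\,|\eta|^2\le C\int\phi^\sharp\,|\eta|^2 ,
\]
where $\phi^\sharp(x)$ is the mean of $\phi$ on the disc of radius $2d(x)$ about $x_i$. Taking $\phi=|u|^2$ proves (c). Taking $\phi=w^2$ gives $\|w\eta\|^2\le C\int(1+|\log d(x)|)\,|\eta|^2$. Now $|\log d(x)|$ is at most $C\Lambda$ outside the ends, and at most $C\Lambda-\log|z_i|$ on $U_i$. The mass of $|\eta|^2$ on $|z_i|\le e^{-t}$ is at most $e^{-2\varepsilon_i(s')t}$, by the expansion in the next paragraph. So $\|w\eta\|^2\le C(\Lambda+Y(s'))$, which proves (b).
\end{proof}

On $U_i$, a form in $\cH_s$ is a sum of multiples of forms $d(z_i^\lambda)$ and $d(\bar z_i^{\lambda})$, with $\lambda>0$ and $\lambda\equiv\pm a_is\pmod 1$. These modes are orthogonal on every disc $|z_i|\le e^{-t}$, and the mass of a mode there is proportional to $e^{-2\lambda t}$. One mode has $\lambda=\varepsilon_i(s)$, and all the others have $\lambda\ge\frac12$. Hence the Hermitian operator on $\cH_s$ which measures the mass in $|z_i|\le e^{-t}$ has the form
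\begin{equation}\label{eq:T}
e^{-2\varepsilon_i(s)t}\,\Pi_i(s)+O(e^{-t}).
\end{equation}
Here $\Pi_i(s)\ge0$ measures the mass of the lowest mode in $U_i$. It has rank at most one, and $\sum_i\Pi_i(s)\le1$.

\begin{lem}\label{lem:mass}
We have $\tr\Pi_i(s)\ge1-2\varepsilon_i(s)\widetilde R(s)$, where $\widetilde R(s)=\big(\sqrt{R(s)}+C\sqrt\Lambda\big)^2$.
\end{lem}

\begin{proof}
Write $\varepsilon=\varepsilon_i(s)$. After complex conjugation we may assume that the lowest mode is $d(z_i^\varepsilon)$. Its squared norm on $U_i$ is $2\pi\varepsilon$. Normalize it and extend it by zero to a form $\psi$ on $P$. Then $\tr\Pi_i(s)$ is the squared norm of the harmonic projection of $\psi$. The Hodge decomposition of $(1,0)$-forms on $X_v$ therefore gives
\[
1-\tr\Pi_i(s)=\sup_u\frac{|(\partial u,\psi)|^2}{\|\partial u\|^2},
\]
where $u$ is $s$-twisted. We have $\|\partial u\|^2=\pi\mathcal D(u)$. By Green's formula on $U_i$, we also have $|(\partial u,\psi)|^2=|(du,\psi)|^2\le2\pi\varepsilon\,\gamma_i(u)^2$. Now apply Lemma \ref{lem:functions}(a).
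\end{proof}

\subsection{The local estimates}
Let $s,s',s''$ be as in \eqref{eq:s}.

\begin{prop}\label{prop:minus}
We have $I_v^-\le R(s'')+C\varrho\big(s'',\Lambda+Y(s')\big)$.
\end{prop}

\begin{proof}
Put $\Lambda'=\Lambda+Y(s')$. The $(-s'')$-twisted functions of finite energy form a Hilbert space under $\mathcal D$. Fix a disc of radius $\frac12$ in $\Omega$ and a branch over it. Let $\mathcal N$ be the hyperplane of functions with mean zero on this disc, and let $u_0$ be a unit vector orthogonal to $\mathcal N$.

For a unit vector $u\in\mathcal N$, the Poincar\'e inequalities for $u$ on the disc and for $|u|$ on $\Omega$ give $c(u)\le C$. Hence $|\int u\,\omega_a\wedge\eta_b|^2\le C\Lambda'$ by Lemma \ref{lem:functions}(b). For $u_0$, Bessel's inequality and Lemma \ref{lem:functions}(a),(b) give
\[
\sum_a\Big|\int u_0\,\omega_a\wedge\eta_b\Big|^2\le\|u_0\eta_b\|^2\le\big(\sqrt{R(s'')}+C\sqrt{\Lambda'}\big)^2 .
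\]
Adding the two contributions, we find $I_v^-\le R(s'')+C(\sqrt{R(s'')\Lambda'}+\Lambda')$. We also have $I_v^-\le CY(s'')$ by Lemma \ref{lem:functions}(c). We conclude by \eqref{eq:rho}.
\end{proof}

\begin{prop}\label{prop:plus}
Let $Y_0\ge1$. Put $\chi=1$ if $Y(s)\le Y_0$, and $\chi=0$ otherwise. Then
\begin{multline*}
I_v^+\ \ge\ \frac1{4(r+1)}\sum_{i=1}^N\frac1{\varepsilon_i(s)}-R(s)+\frac r8R(s')+\frac{\chi\Lambda}{16n^2}\\
-C\Big(\varrho(s,\Lambda)+\varrho(s',\Lambda)+\sqrt{Y(s)Y(s')}\Big)-C(n,Y_0).
\end{multline*}
\end{prop}

\begin{proof}
Take disjoint round annuli in $P$, and parametrize their concentric circles by the logarithm $t$ of the radius. Let $T(t)$ be the operator on $\cH_s$ which measures the mass on one side of the circle. Let $T^0(t)$ be its traceless part, and let $p(t)$ be the mass of $\mu_B/q$ on the same side. Test $E$ on functions which are radial on the annuli and locally constant elsewhere. This shows that $I_v^+$ is at least the sum over the annuli of $\int F(t)\,dt$, where
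\[
F=\frac{\tr\big((T^0)^2\big)}{2(r+1)}+\frac r2\Big(\frac{\tr T}r-p\Big)^2 .
\]
We use the $N$ punctured ends and, if $\chi=1$, one more annulus.

\smallskip\noindent\textit{The ends.} If $T$ has rank at most one and trace $w$, then $F=\frac{w^2}{r+1}-wp+\frac r2p^2$. Write $\varepsilon_i=\varepsilon_i(s)$, $\varepsilon_i'=\varepsilon_i(s')$, $\pi_i=\tr\Pi_i(s)$ and $\tau_i=\frac1q\tr(e_B\Pi_i(s'))$. By \eqref{eq:T}, the ends contribute
\[
\frac1{r+1}\sum_i\frac{\pi_i^2}{4\varepsilon_i}+\frac r8\sum_i\frac{\tau_i^2}{\varepsilon_i'}-\sum_i\frac{\pi_i\tau_i}{2(\varepsilon_i+\varepsilon_i')}+O_n(1).
\]
The third sum is at most $C\sqrt{Y(s)Y(s')}$.

For the first sum, write $R=R(s)$ and $\widetilde R=\widetilde R(s)$. Since $\sum_{i\le N} a_i=0$, the triangle inequality gives $0\le1-2\varepsilon_iR\le1$. So Lemma \ref{lem:mass} implies $\pi_i^2\ge(1-2\varepsilon_iR)^2-4\varepsilon_i(\widetilde R-R)$. Using $\sum\varepsilon_i=1/R$ and $N-1=r+1$, we get
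\[
\sum_i\frac{\pi_i^2}{4\varepsilon_i}\ \ge\ \sum_i\frac1{4\varepsilon_i}-(r+1)R-N(\widetilde R-R).
\]

For the second sum, write instead $R=R(s')$ and $\widetilde R=\widetilde R(s')$. By Lemma \ref{lem:mass}, the positive operator $1-\sum\Pi_i(s')$ has trace at most $r-N+2\widetilde R/R=2(\widetilde R-R)/R$. Hence $\sum\tau_i\ge1-2(\widetilde R-R)/R$, whatever $B$ is. By the Cauchy--Schwarz inequality,
\[
\sum_i\frac{\tau_i^2}{\varepsilon_i'}\ \ge\ R\Big(\sum_i\tau_i\Big)^2\ \ge\ R-4(\widetilde R-R).
\]

In each of the last two displays the left side is nonnegative, the main term is at most $CY$, and $\widetilde R-R\le C(\sqrt{R\Lambda}+\Lambda)$. By \eqref{eq:rho}, the errors may be replaced by $C\varrho(s,\Lambda)$ and $C\varrho(s',\Lambda)$.

\smallskip\noindent\textit{A long annulus.} Suppose $Y(s)\le Y_0$. We may assume that $\Lambda$ is large in terms of $n$. The distances from $x_1$ to the other roots range from $\delta$ to at least $\frac12$. So two consecutive ones $\rho<\rho'$ satisfy $\log(\rho'/\rho)\ge(\Lambda-2)/n$. The annulus $A=\{2\rho<|x-x_1|<\rho'/2\}$ is disjoint from the ends, and it has at least two of the points $x_1,\dots,x_N$ on each side.

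Write $P=P_{\rm in}\cup P_{\rm out}$ with $P_{\rm in}\cap P_{\rm out}=A$. The monodromy around $A$ is nontrivial, so $A$ has no twisted cohomology. By Mayer--Vietoris, $\cH_s$ is the direct sum of the twisted $H^1$ of $P_{\rm in}$ and of $P_{\rm out}$. Both summands are nonzero, by an Euler characteristic count. So there is a unit vector $\omega\in\cH_s$ with $\omega=du$ on $P_{\rm out}$, where $u$ is $s$-twisted.

Let $M(t)$ be the mass of $|\omega|^2$ on $|x-x_1|\ge e^t$. Suppose that the radii $e^t$ and $e^{t+1}$ lie in $A$, and let $\phi$ be a radial cutoff which rises from $0$ to $1$ between them. The form $\omega-d(\phi u)$ is cohomologous to $\omega$, so its norm is at least that of $\omega$. The second term of \eqref{eq:hardy} bounds $u\,d\phi$ in terms of $du$. We deduce
\[
M(t)\le CY_0^2\,\big(M(t)-M(t+1)\big).
\]
Thus $M(t)$ decays geometrically along $A$, at a rate depending only on $n$ and $Y_0$. Symmetrically, there is a unit vector whose mass concentrates on the outer side of $A$. So, outside a set of $t$ of measure $C(n,Y_0)$, the operator $T(t)$ has one eigenvalue at least $\frac34$ and one at most $\frac14$. There $\tr((T^0)^2)\ge\frac18$, and $F\ge1/(16n)$. Therefore $A$ contributes at least $\Lambda/(16n^2)-C(n,Y_0)$.
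\end{proof}

\subsection{Averaging over places and characters}

\begin{proof}[Proof of Theorem \ref{thm:height}]
By Propositions \ref{prop:minus} and \ref{prop:plus}, at each embedding $v$ we have
\[
I_v^+-I_v^-\ \ge\ M_v+\frac{\chi_v\Lambda_v}{16n^2}-C\,\mathrm{Err}_v-C(n,Y_0),
\]
where
\begin{align*}
M_v&=\frac1{4(N-1)}\sum_{i=1}^N\frac1{\|a_is\|}-R(s)+\frac{N-2}8R(s')-R(s''),\\
\mathrm{Err}_v&=\varrho(s,\Lambda_v)+\varrho(s',\Lambda_v)+\varrho\big(s'',\Lambda_v+Y(s')\big)+\sqrt{Y(s)Y(s')} .
\end{align*}
We average $M_v$ over $v$ for a fixed triple, and the other terms over $\cT$ for a fixed $v$.

\smallskip\noindent\textit{The main term.} Let $m$ be a power of the prime $\ell$, and let $1\le b\le n$. As $v$ varies, $bs$ is equidistributed among the fractions of some exact denominator $m'\ge m/(2n)$. The sum of $1/w$ over the integers $1\le w\le m'/2$ prime to $\ell$ is $(1-1/\ell)\log m'+O(1)$. So the mean of $1/\|bs\|$ is $2\log m+O_n(1)$. The same holds for $s'$ and $s''$.

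If $\|s\|\le1/(2n)$, then $R(s)=1/(2n\|s\|)$. Otherwise $R(s)\le C$, because the $a_i$ are coprime. Hence each of $R(s)$, $R(s')$, $R(s'')$ has mean $(\log m)/n+O_n(1)$. The mean of $M_v$ is therefore $\kappa\log m+O_n(1)$, where
\begin{equation}\label{eq:kappa}
\kappa=\frac N{2(N-1)}-\frac2n+\frac{N-2}{8n}\ \ge\ \frac{n-3}{2n}+\frac1{8n}\ \ge\ \frac1{24}.
\end{equation}
Here we used $3\le N\le n+1$ and $n\ge3$.

\smallskip\noindent\textit{The other terms.} The number of generic $s\in\frac1m\ZZ/\ZZ$ with $Y(s)>y$ is at most $Cm/y$. Summing over all generic $s$, it follows that for any $\Lambda\ge1$
\[
\frac1m\sum_s\varrho(s,\Lambda)\le C(1+\log\Lambda),\qquad\frac1m\sum_s\sqrt{Y(s)}\le C,\qquad\frac1m\sum_s\log Y(s)\le C .
\]
For fixed $v$, a triple is determined by any two of $s,s',s''$. Since $|\cT|\ge\epsilon m^2$, the mean of $\mathrm{Err}_v$ over $\cT$ is at most $C\epsilon^{-1}(1+\log\Lambda_v)$. For its third term, one sums first over $s''$ and then over $s'$.

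Choose $Y_0=Y_0(n,\epsilon)$ so large that, for every $v$, we have $\chi_v=1$ on at least half of $\cT$. Then the mean over $\cT$ of $I_v^+-I_v^--M_v$ is at least
\[
\frac{\Lambda_v}{32n^2}-C(n,\epsilon)(1+\log\Lambda_v).
\]
This is bounded below in terms of $n$ and $\epsilon$ alone, whatever the value of $\Lambda_v\ge1$. The theorem now follows from Proposition \ref{prop:global}.
\end{proof}

\section{Non-triviality of the two cycles for superelliptic curves}\label{sec:proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Suppose first that $f\in\overline\QQ[x]$. Consider the regular triples $(k,j,l)$ for which $k$ and $l$ are represented by integers with
\[
0<k,l<\frac mn,\qquad\frac mn<k+l<\frac m{n-1}.
\]
These inequalities cut out a region whose area is a positive multiple of $m^2$. The congruence conditions for regularity have density $\frac18$ if $m$ is a power of $2$, and density $(1-\frac1\ell)(1-\frac2\ell)$ if $m$ is a power of an odd prime $\ell$. So for some $c=c(n)>0$ and all large prime powers $m$, there are at least $2cm^2$ such triples.

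By \eqref{eq:CW}, the spaces $V_k$ and $V_l$ have pure type $(1,0)$. We have $a_i(k+l)<m$ for $i<N$, because $a_i\le n-1$. We also have $m<n(k+l)<2m$. So \eqref{eq:CW} gives $\dim V_j^{1,0}=\dim V_{k+l}^{0,1}=1$.

Let $\cT$ be the set of regular triples for which some piece $B\subset V_j$ has $h(k,B)\le0$. Theorem \ref{thm:height} with $\epsilon=c$ shows that $|\cT|<cm^2$ once $m\ge m_1(n)$. By Lemma \ref{lem:criterion}, at least $cm^2$ of the classes $(e_k\otimes e_j\otimes e_l)\Delta$ are nonzero in $\Griff^2(X^3)\otimes\CC$. They lie in the complex span of the translates of $\Delta$, and in distinct eigenspaces of $\langle\sigma\rangle^3$. So they are linearly independent. This proves the theorem over $\overline\QQ$, since algebraic triviality is unaffected by the extension $\overline\QQ\subset\CC$.

Now let $f\in\CC[x]$ be arbitrary; we may take it monic. The linear relations among the translates of $\Delta$ in $\Griff^2(X^3)$ are witnessed by finitely many cycles and rational functions. These are defined, together with the roots of $f$, over a finitely generated $\overline\QQ$-subalgebra of $\CC$. Specialize at a general $\overline\QQ$-point of it. We obtain $f_0\in\overline\QQ[x]$ with the same multiplicities as $f$, for which all these relations still hold. So the span for $f$ has dimension at least that of the span for $f_0$.
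\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
All but finitely many integers $m$ have a prime power divisor $m'\ge m_1(n)$. The curve $X_{f,m}$ maps onto $X_{f,m'}$, whose Gross--Kudla--Schoen cycle is algebraically nontrivial by Theorem \ref{thm:rank}. We conclude by the two facts in Section \ref{sec:cycles}.
\end{proof}

The Fermat curve $u^m+w^m=1$ maps onto $y^m=x^2(1-x)$ by $(x,y)=(u^m,u^2w)$. This gives the statement about Fermat curves in the introduction.

\subsection{Remarks on the scope of the method}\label{sec:remarks}
For $n=2$ and $N=3$, the formula for $\kappa$ in \eqref{eq:kappa} gives $-\frac3{16}$. So the argument stops at the hyperelliptic curves, as it must.

The assumption that $m$ is large compared with $n$ is used in two essential ways. It produces the main term $\log m$. It also provides eigenspaces of pure Hodge type, which give the good reduction in Lemma \ref{lem:finite} and allow Lemma \ref{lem:criterion} to work with endomorphisms alone. For fixed $m$ and large $n$ there are in general no such eigenspaces, and a different argument would be needed.

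Finally, we detect the Griffiths class by a height. We do not prove that the complex or $\ell$-adic Abel--Jacobi image of the cycle has infinite order, although the Beilinson--Bloch conjectures predict this for curves over $\overline\QQ$.

\end{document}
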